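\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbf{R}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dC}{d_{\cC}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Hilbert domains and negatively curved manifolds]{Hilbert domains Lipschitz equivalent to negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 53C60, Secondary: 52A20, 53C20, 51F30}

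\begin{abstract}
We prove that, up to Lipschitz equivalence, the Gromov hyperbolic Hilbert domains in $\RR^m$ are exactly the complete simply connected Riemannian $m$-manifolds of pinched negative curvature. In particular, every rank one symmetric space of non-compact type is Lipschitz equivalent to a Hilbert domain.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cC$ be a non-empty bounded open convex subset of $\RR^m$, with $m\geq 2$. Two distinct points $p,q\in\cC$ lie on a chord whose endpoints $a,b\in\partial\cC$ we label so that $a,p,q,b$ appear in this order. The formula
$$
\dC(p,q)=\frac12\ln\frac{|q-a|\,|p-b|}{|p-a|\,|q-b|}
$$
defines the \emph{Hilbert metric} of $\cC$, and $(\cC,\dC)$ is called a \emph{Hilbert domain}. It is a proper geodesic space. An ellipsoid gives real hyperbolic space, and a simplex gives a normed vector space.

\medskip

A basic problem, stated for instance in \cite{Ber09}, is to classify Hilbert domains up to Lipschitz equivalence or quasi-isometry. In particular, one would like to know which Riemannian geometries occur among them. In the flat case the answer is complete.

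\begin{theorem}[\cite{Ber09,Ver08}, \cite{CV08}]\label{thm:flat}
The interior of a convex polytope is Lipschitz equivalent to Euclidean space. Conversely, a Hilbert domain which is quasi-isometric to a finite-dimensional normed space is the interior of a convex polytope.
\end{theorem}

In negative curvature, the closest earlier results are the following two.

\begin{theorem}[\cite{CV04}; see also \cite{Foe10}]
If $\partial\cC$ is of class $C^2$ with positive Gauss curvature, then $(\cC,\dC)$ is Lipschitz equivalent to real hyperbolic $m$-space.
\end{theorem}

\begin{theorem}[\cite{Ben03,Ben06}]
A Hilbert domain is Gromov hyperbolic if and only if it is quasisymmetrically convex. For $m=2$, all such domains are quasi-isometric to the hyperbolic plane. For every $m\geq3$, some of them are not quasi-isometric to real hyperbolic $m$-space.
\end{theorem}

Further examples come from the convex projective structures that Kapovich \cite{Kap07} found on some Gromov--Thurston manifolds. These results tell us which convex sets are Gromov hyperbolic, but not which geometries they carry. For example, they do not say whether complex hyperbolic space is one of them.

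\begin{definition}
A \emph{pinched Hadamard manifold} is a complete simply connected Riemannian manifold whose sectional curvature lies between two negative constants. Two metric spaces are \emph{Lipschitz equivalent} if there is a bijection between them which is Lipschitz and has a Lipschitz inverse.
\end{definition}

Our main result says that all pinched Hadamard manifolds occur.

\begin{theorem}\label{thm:main}
Every pinched Hadamard manifold of dimension $m$ is Lipschitz equivalent to a Hilbert domain in $\RR^m$.
\end{theorem}

Such a domain is Gromov hyperbolic, since this property is a quasi-isometry invariant of geodesic spaces. The converse is also true.

\begin{theorem}\label{thm:converse}
Every Gromov hyperbolic Hilbert domain in $\RR^m$ is Lipschitz equivalent to a pinched Hadamard manifold of dimension $m$.
\end{theorem}

Thus, in each dimension, \emph{Gromov hyperbolic Hilbert domains and pinched Hadamard manifolds form the same Lipschitz equivalence classes}. This is the negatively curved counterpart of Theorem~\ref{thm:flat}.

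\medskip

Recall that a domain is \emph{divisible} if a discrete group of projective transformations acts on it cocompactly. Strictly convex divisible domains are Gromov hyperbolic \cite{Ben04}, so the groups that divide them are all quasi-isometric to pinched Hadamard manifolds. In the other direction, we get the following.

\begin{corollary}\label{cor:examples}
The complex and quaternionic hyperbolic spaces, the Cayley hyperbolic plane, the homogeneous manifolds of negative curvature and the universal covers of closed negatively curved manifolds are Lipschitz equivalent to Hilbert domains. So are all products of such spaces and of a Euclidean space.
\end{corollary}

Theorem~\ref{thm:main} has no equivariant version, even in a weak sense.

\begin{corollary}\label{cor:divisible}
There is a Hilbert domain in $\RR^4$ which is quasi-isometric to a finitely generated group, but not to any divisible domain.
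\end{corollary}

\section{Proof of Theorem \ref{thm:main}}

The domain will be the limit of a sequence of smooth convex bodies. The boundary of the $k$-th body, with its second fundamental form suitably rescaled, will be uniformly Lipschitz equivalent to the sphere of radius $1+kL$ in the manifold. To pass from one sphere to the next, we must create a distortion $\Lambda$ which is exponential in $L$. We shall see that this can be done as soon as every direction is expanded by a fixed multiple of $\ln\Lambda$, and negative curvature provides such an expansion for large $L$.

Changing a metric through successive $C^0$-small perturbations is an idea of Nash \cite{Nas54}. The general position argument in Step~2 below is of the kind used in \cite{Thu74,CMS84}, and the logarithmic displacement in Step~5 is modelled on Bernig's map for polytopes \cite{Ber09}.

\medskip

Put $n=m-1$. We denote by $|\cdot|_0$ the Euclidean norm of $\RR^m$, by $(\SS,g_\SS)$ the unit sphere, by $\nabla$ its Levi-Civita connection, and by $\pi(z)=z/|z|_0$ the radial projection. We write $X\asymp Y$ when two positive quantities, or two quadratic forms, are within constant factors of each other.

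The Hilbert metric is the length metric of a continuous Finsler norm which lies between $\frac12\norm{\cdot}_z$ and $\norm{\cdot}_z$, where
$$
\norm{\xi}_z=\inf\{1/s \mid s>0,\ z\pm s\xi\in\cC\}.
$$
So a locally bi-Lipschitz homeomorphism from $\cC$ to a Riemannian manifold is a Lipschitz equivalence if its differential distorts $\norm{\cdot}_z$ by a bounded factor almost everywhere.

Assume $0\in\cC$ and write $\cC=\{N<1\}$, where $N$ is the gauge of $\cC$. We use the polar coordinates
$$
z(t,\theta)=(1-e^{-t})\,\theta/N(\theta),\qquad t>0,\ \theta\in\SS,
$$
and the following norms on $T_\theta\SS$:
$$
\nu_t(\zeta)=\min\{\norm{\xi}_z \mid d\pi_z(\xi)=\zeta\},\qquad z=z(t,\theta).
$$

\begin{lemma}\label{lem:polar}
At every point $z=z(t,\theta)$ with $t\geq1$ where $N$ is differentiable,
$$
\max\{|dt(\xi)|,\nu_t(d\pi\,\xi)\}\leq\norm{\xi}_z\leq|dt(\xi)|+2\nu_t(d\pi\,\xi).
$$
\end{lemma}

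\begin{proof}
We have $dt=dN/(1-N)$ and $\cC\subseteq\{dN_z<1\}$, which gives the first inequality. Moreover $\norm{z}_z=e^t-1=dt(z)$. If $\xi'$ realizes $\nu_t(d\pi\,\xi)$, then $\xi-\xi'$ is a multiple of $z$. Hence $\norm{\xi-\xi'}_z=|dt(\xi-\xi')|\leq|dt(\xi)|+\norm{\xi'}_z$.
\end{proof}

We now describe the objects on which the induction is run. A \emph{smooth gauge} is a smooth, positive, positively $1$-homogeneous function on $\RR^m\smallsetminus\{0\}$ whose Hessian is positive definite on $T\SS$. Such a function is convex.

\begin{definition}
Let $N$ be a smooth gauge, $\delta>0$, and $\Phi$ a diffeomorphism from $\SS$ to a Riemannian manifold $\Sigma$. The \emph{metric} of the triple $(N,\delta,\Phi)$ is $h=\delta^{-1}D^2N|_{T\SS}$. The triple is \emph{$\eta$-regular} if
$$
|\nabla h|_h\leq\eta\qquad\text{and}\qquad|(d\Phi)^{-1}\nabla d\Phi|_h\leq\eta .
$$
Here $\nabla d\Phi$ is computed with the Levi-Civita connections of $g_\SS$ and of $\Sigma$.
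\end{definition}

The \emph{chart at} $p\in\SS$ is the map $x\mapsto\pi(p+x)$, where $T_p\SS$ is identified with $(\RR^n,|\cdot|)$ by an $h$-orthonormal basis. In this chart we put $u(x)=N(p+x)/\delta$, so that $h=D^2u/|p+x|_0$. The Christoffel symbols of $\nabla$ are
\begin{equation}\label{eq:christoffel}
\Gamma_x(\xi,\zeta)=-\frac{\langle x,\xi\rangle_0\,\zeta+\langle x,\zeta\rangle_0\,\xi}{1+|x|_0^2}.
\end{equation}
If $h\geq R^2g_\SS$, they are $O(R^{-2})$ on any fixed ball. So, for a $2\eta$-regular triple, Gronwall's lemma along the rays of the chart gives
\begin{equation}\label{eq:quadratic}
D^2u=I+O(\varrho\eta)\qquad\text{for }|x|\leq\varrho,
\end{equation}
provided that $\varrho\eta$ is small in terms of $n$, and $R$ is large in terms of $n,\varrho,\eta$.

A family of closed Riemannian manifolds has \emph{uniformly bounded geometry} if the injectivity radii are uniformly bounded below and, for each $j\geq0$, the $j$-th covariant derivatives of the curvature are uniformly bounded.

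The next proposition is the heart of the proof. It is essential that the constant $K$ does not depend on $\Lambda$.

\begin{proposition}\label{prop:step}
There are $\eta_0,C_0>0$, depending only on $n$, such that for every $\eta\in(0,\eta_0]$ there is $K=K(n,\eta)\geq2$ with the following property. Let $\Lambda\geq2$, and let $\cF$ be a family of closed Riemannian $n$-manifolds with uniformly bounded geometry. Then there are $q\in(0,\frac12)$, $K_1\geq1$ and $R_0$ for which the statement below holds for all $R\geq R_0$.

Let $\Sigma$ be a member of $\cF$ with its distances multiplied by $R$. Let $(N,\delta,\Phi)$ be a $2\eta$-regular triple with values in $\Sigma$ such that $N\geq\frac12$ on $\SS$, $\delta\leq R^{-2}$ and $h\geq R^2g_\SS$. Assume that the singular values of $d\Phi$ with respect to $h$ lie in $[K\ln\Lambda,\Lambda]$. Then there is an $\eta$-regular triple $(N',q\delta,\Phi')$ with values in $\Sigma$, whose metric we denote by $h'$, such that:
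\begin{enumerate}
\item $|N'-N|\leq C_0\delta$ on $\SS$;
\item $h\leq h'\leq K_1h$;
\item the singular values of $d\Phi'$ with respect to $h'$ lie in $[1/K,K]$;
\item there is a smooth isotopy $(\Phi^s)_{0\leq s\leq1}$ from $\Phi$ to $\Phi'$ with $|\partial_s\Phi^s|\leq K_1$, and the singular values of $d\Phi^s$ with respect to $h$ lie in $[1/K_1,K_1]$.
\end{enumerate}
\end{proposition}

\begin{proof}~

\step{Step 1. Conventions.}
In this proof, the positive constants $C,c$ and those implicit in $O(\cdot)$ and $\asymp$ depend only on $n$. We take $\eta$ small in terms of $n$, put $\eps=\eta\Lambda^{-2}$, and take $K$ so large that
\begin{equation}\label{eq:K}
K\ln\Lambda\geq\eta^{-1}\ln(1/\eps)\qquad\text{for all }\Lambda\geq2 .
\end{equation}
The number $R$ is chosen last. We write $o(1)$ for a quantity that tends to $0$ as $R\to\infty$, with $n,\eta,\Lambda,\cF$ fixed, uniformly in the other data. For a function on a ball of fixed radius, this includes its derivatives of order at most $3$.

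Together with the chart at $p$, we use normal coordinates at $\Phi(p)$. We choose the two orthonormal bases so that $A=d\Phi_p$ is diagonal, with positive entries $\alpha_1,\dots,\alpha_n$. On balls of fixed radius the following statements hold up to $o(1)$:
\begin{itemize}
\item $|p+x|_0=1$, and the Christoffel symbols of $\SS$ and $\Sigma$ vanish;
\item the change between the charts at $p$ and at a point $v$ of the ball $|x|\leq1000$ is affine, as it is an affine map divided by $\langle p+x,v\rangle_0$;
\item the exponential map and the squared distance of $\Sigma$ are the Euclidean ones.
\end{itemize}
Gronwall's lemma applies to $D\Phi$ as it does to $h$. So, for $|x|\leq1000$,
\begin{equation}\label{eq:affine}
D^2u=I+O(\eta),\qquad D\Phi=A(I+O(\eta)),\qquad\Phi(x)=A(x+O(\eta)).
\end{equation}
In particular $\frac12I\leq D^2u\leq2I$ on this ball.

\step{Step 2. An inscribed polytope in general position.}
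Let $V_0$ be a maximal $1$-separated subset of $(\SS,h)$. Fix a chart as above at each $p\in V_0$. We claim that the points of $V_0$ can be moved by at most $\frac1{10}$ so that the new set $V$ has the following properties in the ball $|x|\leq300$ of each of these charts.
\begin{enumerate}
\item[(G1)] For distinct $v_0,\dots,v_j\in V$ with $1\leq j\leq n$, all $j\times j$ minors of the matrix $(v_1-v_0,\dots,v_j-v_0)$ have absolute value at least $c_j$.
\item[(G2)] For distinct $v_0,\dots,v_{n+1}\in V$, the determinant with rows $(1,v_i,u(v_i))$ has absolute value at least $c_{n+1}$.
\end{enumerate}
Here $c_1,\dots,c_{n+1}>0$ depend only on $n$, and we set $c_0=1$.

These conditions are symmetric in the points, which we place one at a time. The point $v$ being placed shares at most $C$ conditions with the points already placed. A condition in (G1) reads $|\ell(v)|\geq c_j$, where $\ell$ is affine with gradient of norm at least $c_{j-1}$. It excludes a set of measure at most $Cc_j/c_{j-1}$. A condition in (G2) holds if $|u(v)-\ell(v)|\geq c_{n+1}/c_n$ for a certain affine function $\ell$. Since $D^2u\geq\frac12I$, it excludes a set of measure at most $C(c_{n+1}/c_n)^{1/2}$. So the claim holds if the ratios $c_j/c_{j-1}$ are small enough.

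\smallskip

Let $P$ be the convex hull of the points $v/N(v)$, $v\in V$. It contains $0$ in its interior, and all these points are vertices of it. For each facet $\tau$, let $a_\tau$ be the linear form equal to $1$ on $\tau$. Then $a_\tau\leq N$ on $V$, and the gauge of $P$ is $\max_\tau a_\tau\geq N$. We identify facets with their radial projections to $\SS$. In a chart we write $a_\tau(x)$ for $a_\tau(p+x)/\delta$.

Work in the chart at some $p\in V_0$. Suppose that $x\in\tau$ and $|x|\leq200$, and put $f=u-a_\tau$, so that $f(x)\leq0$. Let $\gamma$ be the norm of the gradient of $f$ at $x$. Some $y\in V$ lies within distance $2$ of the point obtained by moving $x$ a distance $4$ against this gradient. Hence $0\leq f(y)\leq f(x)-2\gamma+36$, and so
\begin{equation}\label{eq:close}
\gamma\leq18,\qquad -36\leq f(x)\leq 0 .
\end{equation}
As $D^2f\geq\frac12I$, it follows that $f>0$ on the sphere of radius $80$ about $x$. The convex cone $\{N\leq a_\tau\}$ has connected trace on $\SS$, and this trace contains $\tau$. Therefore $\tau$ lies in the ball of radius $80$ about $x$. By (G2) all facets are simplices, and they triangulate $\SS$.

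\smallskip

\emph{Until the end of the proof, we fix $p\in V_0$, a point $x$ with $|x|\leq2$, and a simplex $\sigma$ containing $x$.} Every point of $\SS$ arises in this way. Let $b_v$, $v\in\sigma$, be the affine barycentric coordinates of $\sigma$ in the chart; the notation $v\in\sigma$ always refers to vertices. For any simplex $\tau$, put
$$
f_\tau=a_\sigma-a_\tau=\sum_{v\in\sigma\smallsetminus\tau}f_\tau(v)\,b_v .
$$
There is $c_*\in(0,1)$, depending only on $n$, such that
\begin{equation}\label{eq:protect}
f_\tau(v)\geq c_*\qquad\text{for all }\tau\text{ and all }v\in\sigma\smallsetminus\tau .
\end{equation}
Indeed, fix $v$ and take $\tau\not\ni v$ with $a_\tau(v)$ maximal. The linear function $a\mapsto a(v)$ on the polar polytope of $P$ is not maximal at the vertex $a_\tau$, so it increases strictly along an edge leaving $a_\tau$. Thus $\tau$ is adjacent to a simplex containing $v$, and it lies in the ball of radius $242$. Now (G2) bounds $u(v)-a_\tau(v)=f_\tau(v)$ from below.

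At most $C$ simplices $\tau$ meet $\sigma$. For these, $f_\tau(v)\leq C$ by \eqref{eq:close}, and their barycentric coordinates have bounded gradients by (G1).

\step{Step 3. Smoothing the polytope at every scale.}
Fix a smooth function $\varphi$ on $\RR$ with $\varphi=0$ on $(-\infty,-1]$, $\varphi''>0$ on $(-1,\infty)$ and $\varphi(0)=1$. For a finite family $y=(y_\tau)$ of real numbers, define a regularized maximum $\mathcal M(y)$ by
$$
\sum_\tau\varphi(y_\tau-\mathcal M(y))=1 .
$$
The function $\mathcal M$ is smooth and commutes with adding a constant to all coordinates. We have $\max y\leq\mathcal M(y)<\max y+1$, and the coordinates smaller than $\max y-1$ play no role near $y$. Writing $\varphi_\tau',\varphi_\tau''$ for the derivatives of $\varphi$ at $y_\tau-\mathcal M(y)$, we get
$$
\partial_\tau\mathcal M=\frac{\varphi'_\tau}{\sum\varphi'_{\tau'}},\qquad
D^2\mathcal M(\zeta,\zeta)=\frac{\sum\varphi''_\tau\,(\zeta_\tau-d\mathcal M(\zeta))^2}{\sum\varphi'_{\tau}} .
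$$
Suppose that at most $C$ coordinates are within $1$ of the maximum. Then $\max y-\mathcal M(y)\geq-1+c$. So the derivatives of $\mathcal M$ of any given order are bounded, and $D^2\mathcal M(\zeta,\zeta)\geq c(\zeta_\tau-\zeta_{\tau'})^2$ whenever $y_\tau$ and $y_{\tau'}$ are within some small $c$ of the maximum.

Put $t_*=c_*/4$; we may assume $\eps\leq t_*/2$. For $t\in[\eps,t_*]$, define
$$
N_t=t\delta\,\mathcal M\big((a_\tau/t\delta)_\tau\big)\quad\text{on }\SS,
$$
extend it homogeneously, and put $u_t=N_t(p+\cdot)/\delta$. By \eqref{eq:protect}, only simplices meeting $\sigma$ play a role near $x$. Up to $o(1)$,
$$
u_t=a_\sigma+t\,\mathcal M\big((-f_\tau/t)_\tau\big).
$$

Apart from affine terms, every object constructed below is given near $x$ by a fixed smooth expression in boundedly many functions, with bounds independent of $R$. \emph{We shall compute as if the $o(1)$ terms of Step~1 were zero.} This changes the results by $o(1)$, which is absorbed in the final estimates \eqref{eq:H}--\eqref{eq:Phi} because $\eps$ and $\Lambda$ are fixed before $R$.

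At the point $x$, put
$$
\omega_v=\frac1{b_v(x)+\eps},\qquad B=\sum_{v\in\sigma}\omega_v^2\,db_v^2,\qquad
\lambda_t(\xi)=\sum_{v\in\sigma,\ b_v(x)\leq t/c_*}|db_v(\xi)| .
$$
Then $c|\xi|\leq|\xi|_B\leq C|\xi|/\eps$ and $\lambda_t(\xi)\leq Ct|\xi|_B$.

If $\tau$ plays a role in $u_t$, then $f_\tau(x)\leq t$. By \eqref{eq:protect}, $b_v(x)\leq t/c_*$ for all $v\in\sigma\smallsetminus\tau$, and so $|df_\tau(\xi)|\leq C\lambda_t(\xi)$. Hence
$$
|D^ju_t(\xi_1,\dots,\xi_j)|\leq Ct^{1-j}\lambda_t(\xi_1)\cdots\lambda_t(\xi_j)\qquad(j=2,3).
$$
On the other hand, $D^2u_t\geq0$. If $\tau$ is the neighbour of $\sigma$ across the face opposite to $v$, then $f_\tau=f_\tau(v)b_v$. Therefore
$$
D^2u_t\geq (c/t)\,db_v^2\qquad\text{whenever }b_v(x)\leq ct .
$$
Now set
$$
U=\int_\eps^{t_*}u_t\,\frac{dt}{t^2},\qquad W=I+\int_\eps^{t_*}D^2u_t\,\frac{dt}t .
$$
In the bounds above, the vertex $v$ contributes for $t$ larger than a multiple of $b_v(x)+\eps$. If this threshold exceeds $t_*/2$, then $\omega_v\leq C$, and the term $I$ gives the required lower bound. Integrating, we find at $x$:
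\begin{gather}
D^2U\geq0,\qquad I+D^2U\asymp B,\qquad|D^3U|_B\leq C,\label{eq:U}\\
W\asymp\sum_{v\in\sigma}\omega_v\,db_v^2,\qquad|W\xi|\leq C|\xi|_B,\qquad|(D_\xi W)\xi|\leq C|\xi|_B^2 .\label{eq:W}
\end{gather}
For the last two inequalities, pair with a unit vector $\zeta$ and use $\lambda_t(\zeta)\leq C$.

\step{Step 4. The new gauge.}
Let $b^\tau_v$ be the linear forms on $\RR^m$ such that $z=\sum_{v\in\tau}b_v^\tau(z)v$, with $b^\tau_v=0$ for $v\notin\tau$. Their restrictions to $\SS$ are, in the chart and up to $o(1)$, the barycentric coordinates of $\tau$. On $\SS$, define
$$
\mu_\tau=(\partial_\tau\mathcal M)\big((a_{\tau'}/\eps\delta)_{\tau'}\big),\qquad\beta_v=\sum_\tau\mu_\tau b_v^\tau .
$$
As $\sum\mu_\tau=1$, in the chart $\sum_v\beta_v=1$ and $\sum_v\beta_v\,v$ is the identity map.

The affine function $b^\tau_v-b^\sigma_v$ vanishes at the common vertices of $\sigma$ and $\tau$. So it is a bounded combination of the $b_{v'}$ with $v'\in\sigma\smallsetminus\tau$. If $\tau$ plays a role in $u_\eps$, its value at $x$ and the $B$-norm of its differential are thus $O(\eps)$. Also $|D^j\mu_\tau|_B\leq C$ for $j\leq3$. Hence $|D^j(\beta_v-b^\sigma_v)|_B\leq C\eps$ for $j\leq3$, which gives
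\begin{equation}\label{eq:beta}
|\beta_v|+|D\beta_v|\leq C,\qquad|D^2\beta_v|_B+|D^3\beta_v|_B\leq C\eps .
\end{equation}
By \eqref{eq:affine}, the map $F=\sum_v\beta_v\Phi(v)$ satisfies
\begin{equation}\label{eq:F}
DF=A(I+O(\eta)),\qquad|D^2F|_B+|D^3F|_B\leq C\eps\Lambda .
\end{equation}
In particular, \eqref{eq:K} gives $|DF\,\xi|\geq\ln(1/\eps)|\xi|\geq|\xi|$.

Define a smooth function on $\SS$ by
$$
w=-\frac12\sum_{v,v'\in V}d_\Sigma(\Phi(v),\Phi(v'))^2\,\beta_v\beta_{v'} .
$$
In the chart, $w=|F|^2-\sum_v\beta_v|\Phi(v)|^2$, with $|\Phi(v)|\leq C\Lambda$. Since $\eps\Lambda^2=\eta$,
$$
|w|\leq C\Lambda^2,\qquad D^2w(\xi,\xi)=2|DF\,\xi|^2+O(\eta)|\xi|_B^2,\qquad|D^3w|_B\leq C .
$$
Together with \eqref{eq:U}, this shows that $H=D^2(U+w)$ satisfies
\begin{equation}\label{eq:H}
H(\xi,\xi)\asymp|DF\,\xi|^2+|\xi|_B^2,\qquad|D^3(U+w)|_H\leq C .
\end{equation}

Let $\kappa=(\eps^{-1}-t_*^{-1})^{-1}\in[\eps,2\eps]$, and let $N'$ be the homogeneous extension of
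$$
N'=\kappa\Big(\int_\eps^{t_*}N_t\,\frac{dt}{t^2}+\delta w\Big)\quad\text{on }\SS .
$$
By \eqref{eq:close} we have $|N_t-N|\leq C\delta$ on $\SS$. Also $\kappa|w|\leq C$, so (1) holds. In the chart, $N'(p+\cdot)/\kappa\delta$ has Hessian $H$. Thus $N'$ is a smooth gauge for large $R$.

\step{Step 5. The new map.}
The map $F$ accounts for only one of the two terms of $H$ in \eqref{eq:H}. To account for $B$, we stretch it near the faces of the triangulation.

For $v\in V$, let $O_v:(T_v\SS,h)\to T_{\Phi(v)}\Sigma$ be the isometric factor in the polar decomposition of $d\Phi_v$. In the chart at $v$, consider the vector field
$$
X_v=\int_\eps^{t_*}\big(\operatorname{grad}u_t-\operatorname{grad}u(0)\big)\frac{dt}t .
$$
We view $X_v$ as a map from a neighbourhood of $v$ in $\SS$ to $T_v\SS$, and put $Z_v=\exp_{\Phi(v)}(O_vX_v)$. For $s\in[0,1]$, let $\Phi^s(\theta)$ be the point $y\in\Sigma$ near $\Phi(\theta)$ such that
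$$
(1-s)\exp_y^{-1}\Phi(\theta)+s\sum_v\beta_v(\theta)\exp_y^{-1}Z_v(\theta)=0 .
$$
Up to $o(1)$, this is the equation of a Euclidean barycentre. By the implicit function theorem, for large $R$ it has a unique solution in a ball of large fixed radius about $\Phi(\theta)$, and this solution is smooth in $(s,\theta)$. We have $\Phi^0=\Phi$, and we put $\Phi'=\Phi^1$.

To compute in the chart at $p$, we need the following fact (compare \cite{Li97}): if $E$ is small, the orthogonal polar factor of $A(I+E)$ is $I+O(|E|)$, whatever the positive diagonal matrix $A$. Indeed, write $A(I+sE)=O_sS_s$ with $S_s$ symmetric positive, and put $E_s=(I+sE)^{-1}E$. The antisymmetric matrix $\Omega=O_s^{-1}\partial_sO_s$ satisfies
$$
\Omega S_s+S_s\Omega=S_sE_s-E_s^{T}S_s .
$$
In an orthonormal eigenbasis of $S_s$, this gives $|\Omega_{ij}|\leq|E_s|$.

By \eqref{eq:affine}, for a suitable orthonormal basis at $v$, the change between the charts at $p$ and $v$ has linear part $I+O(\eta)$, and $d\Phi_v$ has matrix $A(I+O(\eta))$. So, in the chart at $p$,
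$$
Z_v=\Phi(v)+(I+E_v)Y_v,\qquad Y_v=\int_\eps^{t_*}\big(\operatorname{grad}u_t-\operatorname{grad}u(v)\big)\frac{dt}t,
$$
where $E_v=O(\eta)$ is a constant matrix. We have $DY_v=W-I$. The gradient of $u_t$ is a convex combination of those of the $a_\tau$ with $\tau$ meeting $\sigma$, so $|Y_v|\leq C\ln(1/\eps)$ by \eqref{eq:close}. Finally,
$$
\Phi'=F+\sum_v\beta_v(I+E_v)Y_v,\qquad\Phi^s=(1-s)\Phi+s\Phi' .
$$
Differentiating and using \eqref{eq:beta}, we get
$$
D\Phi'=DF+O(\ln(1/\eps))+(I+E)W,\qquad E=\sum_v\beta_vE_v=O(\eta).
$$
By \eqref{eq:W}, \eqref{eq:beta}, \eqref{eq:F} and \eqref{eq:H}, it follows that
\begin{equation}\label{eq:upper}
|D\Phi'\,\xi|\leq C|\xi|_H,\qquad|D^2\Phi'(\xi,\xi)|\leq C|\xi|_H^2 .
\end{equation}
By \eqref{eq:K}, a matrix of size $O(\ln(1/\eps))$ is of the form $A\cdot O(\eta)$. Hence
\begin{equation}\label{eq:DPhi}
D\Phi^s=A(I+E')+s(I+E)W,\qquad E'=O(\eta).
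\end{equation}

\step{Step 6. A lower bound for the Jacobian.}
This is where (G1) is used in full. For $1\leq j\leq n$, every $j\times j$ minor of the $(n+1)\times n$ matrix $(\partial_ib_v)$ has absolute value $\asymp1$. Indeed, after deleting the row of a vertex $v_0$ not involved in the minor, we get the inverse of the matrix with columns $v-v_0$. By Jacobi's formula, the minor is, up to sign, a complementary minor of the latter matrix divided by its determinant.

Let $e_j$ be the $j$-th elementary symmetric function of the numbers $\omega_v$, with $e_0=1$. By \eqref{eq:W} and the Cauchy--Binet formula, every principal $j\times j$ minor of $W$ is $\asymp e_j$. Since $W$ is positive definite, all its $j\times j$ minors are $O(e_j)$.

For $J\subseteq\{1,\dots,n\}$, form the matrix whose rows with index in $J$ are those of $(I+E)W$, and whose other rows are those of $I+E'$. By Laplace expansion and the Cauchy--Binet formula, its determinant is the principal minor of $W$ indexed by $J$, plus $O(\eta\,e_{|J|})$. For small $\eta$ it is therefore positive and $\asymp e_{|J|}$. As $A$ is diagonal, expanding \eqref{eq:DPhi} by rows gives
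\begin{equation}\label{eq:det}
\det D\Phi^s\geq c\sum_Js^{|J|}\,e_{|J|}\prod_{i\notin J}\alpha_i .
\end{equation}

Now write $DF=AQ$ with $Q=I+O(\eta)$, and put $B'=\sum_v\omega_v^2(db_v\circ Q^{-1})^2$. The principal $j\times j$ minors of $B'$ are $O(e_j^2)$. By \eqref{eq:H} and \eqref{eq:det},
$$
\det H\leq C\det(A^2+B')\leq C\sum_Je_{|J|}^2\prod_{i\notin J}\alpha_i^2\leq C(\det D\Phi')^2 .
$$
So, with respect to $H$, the map $D\Phi'$ has bounded norm by \eqref{eq:upper}, and its determinant is bounded below. We conclude that
\begin{equation}\label{eq:Phi}
|D\Phi'\,\xi|\asymp|\xi|_H .
\end{equation}

\step{Step 7. Conclusion.}
The term $J=\varnothing$ in \eqref{eq:det} shows that $\det D\Phi^s\geq c$. So each $\Phi^s$ is a covering map homotopic to $\Phi$, hence a diffeomorphism. The upper bounds for $D\Phi^s$ and $\partial_s\Phi^s$ depend only on $n,\eta,\Lambda$. This proves (4).

Put $q=\kappa r^2$, where $r=c\eta$ and $c$ is small. Then $h'=r^{-2}H+o(1)$, and (2) follows from \eqref{eq:H}. By \eqref{eq:H}, \eqref{eq:upper} and \eqref{eq:Phi},
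$$
|\nabla h'|_{h'}+|(d\Phi')^{-1}\nabla d\Phi'|_{h'}\leq Cr+o(1)\leq\eta .
$$
The singular values of $d\Phi'$ with respect to $h'$ are $\asymp r$. This gives (3), after increasing $K$ in terms of $n$ and $\eta$.
\end{proof}

We shall also need to smooth the given manifold.

\begin{theorem}[\cite{Shi89}, \cite{Kap05}]\label{thm:smoothing}
Let $g$ be a complete Riemannian metric of bounded curvature. There is a Ricci flow $(g_t)$ starting at $g$ such that, for small $t>0$, the metric $g_t$ is Lipschitz equivalent to $g$, every covariant derivative of its curvature is bounded, and its sectional curvature lies in $[\inf\sec_g-Ct,\ \sup\sec_g+Ct]$, with $C$ independent of $t$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]~

Let $M$ be a pinched Hadamard $m$-manifold. By Theorem~\ref{thm:smoothing}, we may assume that $-b^2\leq\sec\leq-a^2<0$ and that every covariant derivative of the curvature is bounded.

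\step{The spheres of $M$.}
Fix $o\in M$, identify $T_oM$ with $\RR^m$, and let $\rho$ be the distance to $o$. On $\{\rho\geq1\}$, the Hessian of $\rho$ vanishes in the radial direction, and its other eigenvalues lie in $[a,b']$ with $b'=b\coth b$.

All covariant derivatives of $\rho$ are bounded on this set. To see it, let $T$ be the derivative of order $j\geq3$, and assume the lower ones bounded. Differentiating $|d\rho|^2=1$ and commuting derivatives, we find that the radial derivative of $T$ is $-\mathcal ST+O(1)$. Here $\mathcal S$ is the Hessian of $\rho$ acting on tensors as a derivation. The operator $\mathcal S$ is symmetric, and it is at least $a$ on the orthogonal complement of $d\rho^{\otimes j}$, which contains $T$. So $\partial_\rho|T|\leq-a|T|+O(1)$, and $T$ is bounded.

Since $M$ has bounded geometry and $|d\rho|=1$, it follows that the spheres of radius at least $1$ about $o$ form a family $\cF$ with uniformly bounded geometry.

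Given $L$ and $R$, let $\Sigma_k$ be the sphere of radius $1+kL$ with its distances multiplied by $R$. The radial map $\Pi_k:\Sigma_k\to\Sigma_{k+1}$ has singular values in $[e^{aL},e^{b'L}]$. It comes from the flow of the gradient of $\rho$, whose derivatives are bounded. So, for fixed $L$, we have $|\nabla d\Pi_k|=O(1/R)$ uniformly in $k$.

\step{The induction.}
Fix $\eta\leq\eta_0$, small in terms of $n$, and let $K$ be given by Proposition~\ref{prop:step}. Start with
$$
N_0=|\cdot|_0,\qquad\delta_0=R^{-2},\qquad\Phi_0=\exp_o|_\SS:\SS\to\Sigma_0 .
$$
Then $h_0=R^2g_\SS$, and the triple is $\eta$-regular for large $R$. The singular values of $d\Phi_0$ lie in $[1/K_0,K_0]$ for some $K_0\geq K$ independent of $R$. Choose $L$ so large that
$$
e^{aL}/K_0\geq K\ln\Lambda,\qquad\text{where }\Lambda=K_0e^{b'L}.
$$
This is possible because $K$ does not depend on $\Lambda$. Finally, take $R$ large.

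Suppose that $(N_k,\delta_k,\Phi_k)$ is an $\eta$-regular triple with values in $\Sigma_k$, that $h_k\geq R^2g_\SS$, and that the singular values of $d\Phi_k$ lie in $[1/K_0,K_0]$. Then $(N_k,\delta_k,\Pi_k\circ\Phi_k)$ is $2\eta$-regular, with singular values in $[K\ln\Lambda,\Lambda]$. Proposition~\ref{prop:step} yields the next triple, with $\delta_{k+1}=q\delta_k$, and an isotopy $\Phi^s_k$ from $\Pi_k\circ\Phi_k$ to $\Phi_{k+1}$. At every stage $|N_k-1|\leq2C_0R^{-2}\leq\frac12$ on $\SS$, so the induction goes on forever.

The $N_k$ converge to a convex homogeneous function $N$ such that, on $\SS$,
\begin{equation}\label{eq:limit}
\tfrac12\leq N\leq\tfrac32,\qquad|N-N_k|\leq2C_0\delta_k .
\end{equation}
We put $\cC=\{N<1\}$.

\step{The Hilbert metric of $\cC$.}
Let $t_k=\ln(1/\delta_k)$. We claim that, with constants depending only on $n$,
\begin{equation}\label{eq:nu}
c\,|\zeta|_{h_k}\leq\nu_t(\zeta)\leq(C/q)\,|\zeta|_{h_k}\qquad\text{for }t\in[t_k,t_{k+1}].
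\end{equation}
Let $z=z(t,\theta)$, so that $|z|_0\asymp1$. The vectors with $d\pi_z(\xi)=\zeta$ are those of the form $\xi=|z|_0(\zeta+\gamma\theta)$, $\gamma\in\RR$. In the chart at $\theta$ of the $k$-th triple,
$$
\frac{d^2}{ds^2}N_k(z+s\xi)=\frac{|z|_0\,\delta_k}{(1+s\gamma)^3}\,D^2u(\zeta,\zeta),
$$
where $D^2u$ is taken at the point $s\zeta/(1+s\gamma)$. Put $\Delta(s)=N(z+s\xi)+N(z-s\xi)-2N(z)$. If $|s\gamma|\leq\frac12$ and $|s\zeta|_{h_k}\leq\varrho/2$, then \eqref{eq:quadratic} and \eqref{eq:limit} give
\begin{equation}\label{eq:Delta}
c\,|s\zeta|_{h_k}^2-C\leq\Delta(s)/\delta_k\leq C|s\zeta|^2_{h_k}+C .
\end{equation}
The constants here do not depend on $\varrho$. We choose $\varrho\geq2$ with $c\varrho^2/4-C>2$. This depends only on $n$, so we may assume that $\eta$ was taken small enough for \eqref{eq:quadratic} to apply.

If $\norm{\xi}_z<1$, then $|\gamma|\leq C$, and $\Delta(s)\leq2\delta_k$ for $|s|\leq1$. By \eqref{eq:Delta}, the number $|s\zeta|_{h_k}$ cannot reach $\varrho/2$ while $|s|\leq\min\{1,1/(2|\gamma|)\}$. Hence $|\zeta|_{h_k}\leq C$, which is the first inequality in \eqref{eq:nu}.

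Conversely, let $|\zeta|_{h_k}=1$. Choose $\gamma$ so that a subgradient of $N$ at $z$ vanishes on $\xi$. Then $|\gamma|\leq3/R$ and $N(z\pm\xi)\geq N(z)$. By \eqref{eq:Delta}, $N(z\pm\xi)\leq N(z)+C\delta_k$. Since $1-N(z)\geq q\delta_k$, convexity gives $\norm{\xi}_z\leq C/q$. This proves \eqref{eq:nu}.

\step{The Lipschitz equivalence.}
For $t=(1-s)t_k+st_{k+1}$ with $s\in[0,1]$, let $\Psi(z(t,\theta))$ be the point at distance $1+(k+s)L$ from $o$ on the ray through $\Phi_k^s(\theta)$. On the compact set $\{N\leq1-\delta_0\}$, put
$$
\Psi(z)=\exp_o\big(N(z)\,\pi(z)/(1-\delta_0)\big),\qquad\Psi(0)=o .
$$
These formulas agree on the overlaps and define a locally bi-Lipschitz homeomorphism $\Psi:\cC\to M$.

By Lemma~\ref{lem:polar} and \eqref{eq:nu}, on $\{t_k\leq t\leq t_{k+1}\}$ the norm $\norm{\cdot}_z$ is almost everywhere equivalent to that of $dt^2+h_k$, uniformly in $k$. In polar coordinates, $d\Psi$ is block triangular. Its radial block is the constant $L/\ln(1/q)$. By property (4) and the bounds on the Hessian of $\rho$, its other blocks and the inverse of its tangential block are bounded independently of $k$. Hence $\Psi$ is a Lipschitz equivalence, and Theorem~\ref{thm:main} is proved.
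\end{proof}

\section{Proof of Theorem \ref{thm:converse}}

We keep the notation of Lemma~\ref{lem:polar}. In this section, constants may depend on $\cC$. We first replace the norms $\nu_t$ by smooth metrics that grow exponentially. The rescaling argument used for this follows Benz\'ecri's method as in \cite{Ben03}. It relies on the fact that \emph{a Gromov hyperbolic Hilbert domain is strictly convex} (see \cite{Ben03}).

\begin{proposition}\label{prop:metrics}
If $(\cC,\dC)$ is Gromov hyperbolic, there are $\alpha>0$ and smooth Riemannian metrics $g_k$ on $\SS$, $k\geq1$, such that:
\begin{enumerate}
\item $|\cdot|_{g_k}\asymp\nu_t$ for $k\leq t\leq k+1$;
\item $|\nabla g_k|_{g_k}+|\nabla^2g_k|_{g_k}\leq C$;
\item $c\,g_\SS\leq g_j\leq Ce^{-4\alpha(k-j)}g_k$ for $j\leq k$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\norm{z'-z}_z\leq\frac12$, convexity shows that $\norm{\cdot}_{z'}$ and $\norm{\cdot}_z$ are within a factor $2$ of each other, and so are $1-N(z')$ and $1-N(z)$. In particular $\nu_t\asymp\nu_{t'}$ for $t,t'\geq\frac14$ with $|t-t'|\leq1$. As $\cC$ is bounded, we also have $|\xi|_0\leq C\norm{\xi}_z$, and so $\nu_t\geq c|\cdot|_0$ for $t\geq1$.

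\smallskip

Next, the norm $\nu_t$ varies slowly on $\SS$. Precisely, in the chart $x\mapsto\pi(\theta+x)$, its value at $x$ is uniformly equivalent to its value at $0$ as long as $\nu_t(x)\leq c$, for some small $c$. Indeed, let $z=z(t,\theta)$ and choose $\xi=|z|_0(x+\gamma\theta)$ with $\norm{\xi}_z\leq c$. Then $|\gamma|\leq\frac12$. The point $z'=z+\xi/(1-\gamma)$ lies on the ray through $\theta+x$, and $\norm{z'-z}_z\leq\frac12$. So, up to bounded factors, the two norms of $\zeta\in T_\theta\SS$ to be compared are
$$
\min_{s}\norm{\zeta+sz}_z\qquad\text{and}\qquad\min_s\norm{\zeta+sz'}_z .
$$
Taking the scalar product with $\theta$ shows that, in both expressions, $|s|$ is at most $C$ times the norm being minimized. Hence they are comparable.

We can now use the standard covering for a slowly varying norm \cite[\S1.4]{Hor90}. There are points $\theta_i$ such that the $\nu_k$-balls of a small fixed radius in their charts cover $\SS$, while the doubled balls have bounded overlap. In each of these charts, take a constant Euclidean metric equivalent to $\nu_k^2$ at $\theta_i$, and multiply it by a standard cut-off function supported in the doubled ball. Let $g_k$ be the sum of these tensors. Then (1) holds. Since $\nu_k\geq c|\cdot|_0$, the changes of charts and the symbols \eqref{eq:christoffel} have bounded derivatives in coordinates normalized by $\nu_k$. This gives (2).

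\smallskip

For $t\leq t'$ we have $z(t,\theta)=\lambda z(t',\theta)$ with $\lambda\leq1$, and
\begin{equation}\label{eq:monotone}
\norm{\lambda\xi}_{\lambda z}\leq\norm{\xi}_z,\qquad d\pi_{\lambda z}(\lambda\xi)=d\pi_z(\xi).
\end{equation}
So $\nu_t$ is non-decreasing in $t$. To get (3), it suffices to find $j$ such that $\nu_{t+j}\geq2\nu_t$ for all $t\geq1$.

Suppose there is no such $j$. Then there are $t_j\geq1$ and $\zeta_j\in T_{\theta_j}\SS$ with $\nu_{t_j+j}(\zeta_j)=\frac12$ and $\nu_{t_j}(\zeta_j)\geq\frac14$. Put
$$
z_j=z(t_j,\theta_j),\qquad z_j'=z(t_j+j,\theta_j),\qquad y_j=\theta_j/N(\theta_j)\in\partial\cC .
$$
Let $\xi_j$ realize $\nu_{t_j+j}(\zeta_j)$. Then $z_j'\pm\xi_j\in\cC$, and \eqref{eq:monotone} gives $\frac14\leq\norm{\xi_j}_{z_j}\leq1$. Moreover $\norm{y_j-z_j}_{z_j}=1$ and $\norm{y_j-z_j'}_{z_j}=e^{-j}$.

Apply an affine map sending $z_j$ to $0$ and $\norm{\cdot}_{z_j}$ to a norm uniformly equivalent to $|\cdot|_0$. Along a subsequence, the images of $\cC$ converge locally to an open convex set $\cC_\infty$ that contains $0$ and no line. The images of $y_j$ and $z_j'$ converge to a point $y\in\partial\cC_\infty$, and those of $\xi_j$ to a vector $\xi\neq0$. Then $y\pm\xi\in\overline{\cC_\infty}$, so $\partial\cC_\infty$ contains a segment. But the Hilbert distances converge, so the four-point condition of Gromov passes to $\cC_\infty$, which is projectively equivalent to a bounded domain. This contradicts the fact recalled above.
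\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]~

Let $\psi$ be the convolution of $s\mapsto\max\{\sinh\alpha s,0\}$ with a non-zero smooth function $\chi\geq0$ supported in $[0,\frac12]$. Then $\psi=0$ on $(-\infty,0]$, $\psi\geq c$ on $[1,\infty)$, and
\begin{equation}\label{eq:psi}
\psi'\geq\alpha\psi,\qquad\psi''\geq\alpha^2\psi,\qquad\psi+\psi'+\psi''\leq Ce^{\alpha s}.
\end{equation}
For $T\geq1$, consider on $\RR^m$ the metric $dr^2+G_r$ in polar coordinates, where
$$
G_r=\frac{\sinh^2\alpha r}{\alpha^2}\,g_\SS+e^{2\alpha T}\sum_{k\geq1}\psi(r-T-k)^2g_k .
$$
It has constant curvature $-\alpha^2$ for $r\leq T$, so it is smooth at the origin. It is clearly complete.

For $t\geq0$, put $\widehat G_t=e^{-2\alpha T}G_{T+t}$ and $k=\lfloor t\rfloor+1$. By \eqref{eq:psi} and Proposition~\ref{prop:metrics}, the terms of $\widehat G_t$ and their derivatives are dominated, in the norm of $g_k$, by a geometric series. So, with constants independent of $t$ and $T$,
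\begin{equation}\label{eq:G}
\widehat G_t\asymp g_k,\qquad|\partial_t^i\nabla^j\widehat G_t|_{\widehat G_t}\leq C\quad(i+j\leq2).
\end{equation}
Let $S=\frac12G_r^{-1}\partial_rG_r$ be the shape operator of the spheres. For $r\geq T$, \eqref{eq:G} shows that $S$ and $G_r^{-1}\partial_r^2G_r$ are bounded. It also shows that the intrinsic curvature of $G_r$ is $O(e^{-2\alpha T})$, and that the covariant derivative of $S$ for $G_r$ is $O(e^{-\alpha T})$. In particular, the curvature of $dr^2+G_r$ is bounded.

Write $G_r=\sum_{k\geq0}\psi_k(r)^2g_k$ with $g_0=g_\SS$. Each $\psi_k$ satisfies the first two inequalities in \eqref{eq:psi}. The first one gives $S\geq\alpha$. By the Gauss equation, planes tangent to the spheres have curvature at most $-\alpha^2+O(e^{-2\alpha T})$.

For a unit vector $X$ tangent to a sphere, the Cauchy--Schwarz inequality gives $|SX|^2\leq\sum\psi_k'^2g_k(X,X)$. Hence
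$$
\sec(X,\partial_r)=-\tfrac12\partial_r^2G_r(X,X)+|SX|^2\leq-\sum_k\psi_k\psi_k''\,g_k(X,X)\leq-\alpha^2 .
$$
The remaining components of the curvature are $O(e^{-\alpha T})$ by the Codazzi equation. So, for large $T$, all sectional curvatures are at most $-\alpha^2/2$, and we have a pinched Hadamard manifold.

Fix such a $T$. For $t\geq1$, send $z(t,\theta)$ to the point with polar coordinates $(T+t,\theta)$, and extend this map radially to the compact set $\{N\leq1-e^{-1}\}$. By Lemma~\ref{lem:polar}, Proposition~\ref{prop:metrics} and \eqref{eq:G}, this is a Lipschitz equivalence.
\end{proof}

\section{Proofs of Corollaries \ref{cor:examples} and \ref{cor:divisible}}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
The spaces in the first sentence are pinched Hadamard manifolds; for homogeneous manifolds, simple connectedness is Kobayashi's theorem \cite{Kob62}. So Theorem~\ref{thm:main} applies. For products, note that an interval is isometric to $\RR$, and that the norm $\norm{\cdot}_z$ of a Cartesian product of domains is the maximum of the norms of the factors (compare \cite{Ver15}).
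\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:divisible}]
Let $\cC\subseteq\RR^4$ be Lipschitz equivalent to the complex hyperbolic plane $M$. It is quasi-isometric to any cocompact lattice of $\mathrm{PU}(2,1)$. Suppose it is also quasi-isometric to a domain $\cC'$ divided by a group $\Gamma$. We apply the classical obstruction given by Pontryagin classes.

The group $\Gamma$ is quasi-isometric to $M$, so by Chow's theorem \cite{Cho96} it acts properly and cocompactly on $M$ by isometries. After passing to a subgroup of finite index, we may assume that $\Gamma$ is torsion-free, acts holomorphically on $M$, and preserves the orientation of $\cC'$. Then $\cC'/\Gamma$ and $M/\Gamma$ are homotopy equivalent closed oriented $4$-manifolds. The signature of $M/\Gamma$ is one third of its Euler characteristic, which is positive.

On the other hand, $\Gamma$ lifts to a linear group preserving the cone over $\cC'$. The quotient of this cone is an affine manifold diffeomorphic to $(\cC'/\Gamma)\times\RR$. So the tangent bundle of $\cC'/\Gamma$ is stably flat, and its first real Pontryagin class vanishes. By Hirzebruch's theorem the signature is zero, a contradiction.
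\end{proof}

\begin{thebibliography}{99}

\bibitem{Ben03} Y.~Benoist, Convexes hyperboliques et fonctions quasisym\'etriques, \emph{Publ. Math. IH\'ES} 97 (2003), 181--237.

\bibitem{Ben04} Y.~Benoist, Convexes divisibles I, in \emph{Algebraic groups and arithmetic}, Tata Inst. Fund. Res., 2004, 339--374.

\bibitem{Ben06} Y.~Benoist, Convexes hyperboliques et quasiisom\'etries, \emph{Geom. Dedicata} 122 (2006), 109--134.

\bibitem{Ber09} A.~Bernig, Hilbert geometry of polytopes, \emph{Arch. Math.} 92 (2009), 314--324.

\bibitem{CMS84} J.~Cheeger, W.~M\"uller and R.~Schrader, On the curvature of piecewise flat spaces, \emph{Comm. Math. Phys.} 92 (1984), 405--454.

\bibitem{Cho96} R.~Chow, Groups quasi-isometric to complex hyperbolic space, \emph{Trans. Amer. Math. Soc.} 348 (1996), 1757--1769.

\bibitem{CV04} B.~Colbois and P.~Verovic, Hilbert geometry for strictly convex domains, \emph{Geom. Dedicata} 105 (2004), 29--42.

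\bibitem{CV08} B.~Colbois and P.~Verovic, Hilbert domains quasi-isometric to normed vector spaces, arXiv:0804.1619.

\bibitem{Foe10} T.~Foertsch, On rough-isometry classes of Hilbert geometries, \emph{Pacific J. Math.} 245 (2010), no.~2.

\bibitem{Hor90} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem{Kap07} M.~Kapovich, Convex projective structures on Gromov--Thurston manifolds, \emph{Geom. Topol.} 11 (2007), 1777--1830.

\bibitem{Kap05} V.~Kapovitch, Curvature bounds via Ricci smoothing, \emph{Illinois J. Math.} 49 (2005), 259--263.

\bibitem{Kob62} S.~Kobayashi, Homogeneous Riemannian manifolds of negative curvature, \emph{T\^ohoku Math. J.} 14 (1962), 413--415.

\bibitem{Li97} R.-C.~Li, Relative perturbation bounds for the unitary polar factor, \emph{BIT} 37 (1997), 67--75.

\bibitem{Nas54} J.~Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396.

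\bibitem{Shi89} W.-X.~Shi, Deforming the metric on complete Riemannian manifolds, \emph{J. Differential Geom.} 30 (1989), 223--301.

\bibitem{Thu74} W.~Thurston, The theory of foliations of codimension greater than one, \emph{Comment. Math. Helv.} 49 (1974), 214--231.

\bibitem{Ver08} C.~Vernicos, Lipschitz characterisation of polytopal Hilbert geometries, arXiv:0812.1032.

\bibitem{Ver15} C.~Vernicos, On the Hilbert geometry of products, \emph{Geom. Dedicata} 177 (2015).

\end{thebibliography}

\end{document}
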